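\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{\sc Remark}
\newtheorem{example}[lemma]{\sc Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Co}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\T}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\M}{\mathcal M}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\Mc}{\mathcal M^{\mathrm{ct}}}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Hum}{\mathcal H}
\newcommand{\Sk}{\mathsf S}
\newcommand{\G}{\mathrm G}
\newcommand{\SG}{\mathrm{SG}}
\newcommand{\Aut}{\mathrm{Aut}}
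\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Gal}{\mathrm{Gal}(\overline{\Q}/\Q)}

\title{Galois symmetries of Cohomological Field Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Modular operads, moduli spaces of stable curves, cohomological field theories, Grothendieck--Teichm\"uller theory, Hecke operators, Galois representations.}

\begin{document}

\begin{abstract}
We study the automorphisms of the modular operad $H_\bullet(\oM)$ which governs cohomological field theories (CohFTs). Those compatible with cup products form a proreductive group. We prove that this group acts in genus one exactly through the Zariski closure of the absolute Galois group of $\Q$: a product of copies of $\GL_2$ with linked determinants, one for each cuspidal Hecke eigenform of level one. The operations of genus at most one admit a much larger symmetry group, which we also compute; it is gluing into genus two that imposes the Hecke operators. As a consequence, CohFTs have symmetries beyond the Givental and Grothendieck--Teichm\"uller groups, and they satisfy quadratic equations indexed by pairs of eigenforms.
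\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Galois groups and towers of moduli spaces}
Grothendieck's programme \cite{Gro} suggests that the absolute Galois group of $\Q$ can be recovered from the topology of the moduli spaces of curves, as the group of all symmetries respecting the operations between them. In genus zero, the symmetries of the completed fundamental groupoids form Drinfeld's Grothendieck--Teichm\"uller groups \cite{Dri}, which are homotopy automorphism groups of operads \cite{Fre,Hor,BHR}. Actions in higher genus were constructed in \cite{HLS,NS} and, recently, in \cite{BR,LNS}.

\medskip

After linearisation, the question is whether Galois symmetries are Zariski dense among all symmetries. Genus zero only sees mixed Tate motives. There, Brown \cite{Bro} proved that the motivic Galois group embeds into the proalgebraic Grothendieck--Teichm\"uller group. Equality is the Deligne--Drinfeld conjecture, a proof of which has been announced in \cite{OAI}. The next motives in the tower are those of cusp forms, which occur in the cohomology of $\oM_{1,n}$. The present paper answers the question for all of these.

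\subsection*{Automorphisms of the Deligne--Mumford--Knudsen modular operad}
The homology groups $H_\bullet(\oM_{g,n})$ form a modular operad \cite{GK}, whose algebras are the cohomological field theories of Kontsevich and Manin \cite{KM}. Dotsenko, Shadrin, Vaintrob and Vallette \cite{DSVV} used graph complexes to construct universal symmetries of CohFTs and of their homotopy and quantum versions, among them the Givental group and the prounipotent Grothendieck--Teichm\"uller group. In \cite[Section~3.4]{DSVV}, they single out the deformations of the identity map of $H_\bullet(\oM)$ as the problem that should connect their theory with Grothendieck's programme, and they leave it open.

\medskip

Let $\G_h$ be the group of automorphisms of the graded rings $H^\bullet(\oM_{g,n})$, for $g\leqslant h$, that commute with the permutations of points and with the gluing maps. The case $h=\infty$ is the automorphism group of the whole Hopf modular operad. The definition is purely topological, and $\Gal$ maps to $\G_\infty(\Q_\ell)$ for every prime $\ell$. Let $\Sk_k$ be the parabolic cohomology group of level one and weight $k$. It is a symplectic vector space, which splits over $\Co$ into planes $M_f$ indexed by the normalised cuspidal eigenforms $f$ of weight $k(f)=k$. We prove the following.

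\begin{itemize}
\item All the groups $\G_h$ are proreductive (Proposition~\ref{prop:reductive}).
\item The group $\G_1$ consists of all families $(t,(\gamma_k)_k)$, where $\gamma_k$ is a symplectic similitude of $\Sk_k$ with multiplier $t^{k-1}$ (Theorem~\ref{thm:G1}).
\item For every $2\leqslant h\leqslant\infty$, the image of $\G_h$ in $\G_1$ is the group $\mathbf M$ with complex points
\[
\mathbf M(\Co)=\Big\{\big(t,(\gamma_f)_f\big)\in\Co^\times\times\prod_f\GL(M_f)\ \Big|\ \det\gamma_f=t^{k(f)-1}\Big\}\ .
\]
For every $\ell$, this image is the Zariski closure of the image of $\Gal$ (Theorem~\ref{thm:main}).
\end{itemize}

The last statement is our main result. It extends to the even cohomology in genus two (Corollary~\ref{cor:Tate}). We do not determine $\G_\infty$ itself: its action on the odd cohomology in genus two, and in higher genus, remains open.

\subsection*{Hecke operators and the gluing maps}
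The size of the Galois image is classical, see Ribet \cite{Rib}. The new point is the upper bound: every automorphism commutes with every Hecke operator, although isogenies are not among the operations of the tower.

\medskip

Graber and Pandharipande \cite{GP} observed that the bielliptic locus in $\oM_{2,20}$ restricts to the diagonal of $\oM_{1,11}\times\oM_{1,11}$, and Lian \cite{Lia} showed that loci of covers of higher degree restrict to Hecke correspondences. They used this to produce non-tautological classes; see also \cite{PT}. We use closely related classes, attached to Humbert surfaces. Since these need not be tautological, an automorphism has no evident reason to fix them. We show that, for the surfaces parametrising non-simple abelian surfaces, the classes become tautological after multiplication by one boundary divisor. A Hodge index argument then shows that this multiplication loses none of the information carried by the Hecke correspondences.

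\subsection*{Symmetries of CohFTs}
Part of this structure survives if one forgets the cup product. We prove that the pullback along the gluing of two genus one curves has image equal to the Hecke algebra in $\Sk_k\otimes\Sk_k$ (Theorem~\ref{thm:gluing}). It follows that the degree zero homology of the deformation complex proposed in \cite{DSVV} surjects onto $\prod_f\mathfrak{sl}_2$. In particular, the symmetries of $H_\bullet(\oM)$ are not prosolvable, whereas the proalgebraic Grothendieck--Teichm\"uller group is. They act non-trivially on the CohFTs of Pandharipande and Zvonkine \cite{PZ}, even modulo the Givental group.

\medskip
\paragraph{\bf Layout.}
Section~1 introduces the automorphism groups and proves their reductivity. Section~2 treats genus at most one and recalls the Galois image. Section~3 constructs the Humbert classes and proves the main theorem. Section~4 contains the applications to CohFTs.

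\medskip
\paragraph{\bf Conventions.}
Cohomology has rational coefficients, and geometric arguments take place over $\Co$. We write $\Mc_{g,n}$ for the moduli stack of curves of compact type, $\A_g$ for that of principally polarised abelian varieties, and $\lambda$ for the first Chern class of the Hodge bundle. The coarse spaces of our stacks are quotients of smooth varieties by finite groups, so Hodge theory applies to them. The Weil operator is denoted by $C$.

All our groups are closed subgroup schemes of countable products of general linear groups over $\Q$. Inclusions between such groups, and images of morphisms, can be computed on complex points. Reductive groups are not assumed to be connected.

\section{Automorphism groups}

In this section, we define the groups under study. We show that compatibility with pullbacks and cup products forces compatibility with pushforwards and polarisations, up to one character.

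\subsection{Definitions}
The \emph{gluing maps} are the maps
\[
\oM_{g',n'+1}\times\oM_{g'',n''+1}\to\oM_{g'+g'',n'+n''}
\qquad\text{and}\qquad
\oM_{g-1,n+2}\to\oM_{g,n}\ .
\]
Their pullbacks are dual to the structure maps of the modular operad $H_\bullet(\oM)$.

\begin{definition}[Automorphism groups]
Let $1\leqslant h\leqslant\infty$. For a commutative $\Q$-algebra $R$, the group $\Aut_h(R)$ consists of the families of degree preserving, $\mathbb S_n$-equivariant, $R$-linear automorphisms of $H^\bullet(\oM_{g,n})\otimes R$, for $g\leqslant h$ and $2g+n>2$, that commute with the pullbacks along all gluing maps whose target has genus at most $h$. The subgroup $\G_h\subset\Aut_h$ consists of the families of algebra automorphisms.
\end{definition}

Thus $\Aut_\infty$ is the automorphism group of the graded modular operad $H_\bullet(\oM)$, and $\G_\infty$ is its automorphism group as a Hopf modular operad.

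\begin{example}\leavevmode
\begin{enumerate}
\item The \emph{weight cocharacter} $w\colon\Gm\to\G_h$ lets $s$ act by $s^q$ on $H^q$.
\item The Weil operator is an element of $\G_h(\R)$.
\item The stacks and the gluing maps are defined over $\Q$. So the comparison with \'etale cohomology gives a morphism $\Gal\to\G_h(\Q_\ell)$.
\end{enumerate}
\end{example}

We will repeatedly use the following known results.

\begin{itemize}
\item[(F1)] Let $U$ be the complement of a normal crossings divisor in a smooth proper $X$. The image of $H^q(X)\to H^q(U)$ is the lowest weight part $W_qH^q(U)$, and its kernel is spanned by the pushforwards from the normalised boundary components \cite[Corollaires~3.2.17 and~8.2.8]{DelH}. Dually, a class whose pullbacks to these components vanish comes from $H^q_c(U)$.

\item[(F2)] We have $H^1(\oM_{g,n})=0$. The pullbacks along the gluing maps are jointly injective on $H^q(\oM_{g,n})$ for $q\leqslant n-4$ if $g=0$, for $q\leqslant 2g-2$ if $n=0$, and for $q\leqslant 2g-3+n$ otherwise \cite[Theorem~2.1 and Lemma~2.6]{AC}.

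\item[(F3)] The classes of closed boundary strata span the cohomology of $\oM_{0,n}$ \cite{Kee} and the even cohomology of $\oM_{1,n}$ \cite{Pet1}.
\end{itemize}

\subsection{The multiplier and reductivity}

\begin{lemma}\label{lem:t}
There is a character $t\colon\G_h\to\Gm$ through which $\G_h$ acts on $H^2(\oM_{g,n})$, for all $g\leqslant h$ and all $n$.
\end{lemma}

\begin{proof}
Let $\gamma\in\G_h(\Co)$ act by $t$ on the line $H^2(\oM_{0,4})$ and by $t'$ on the line $H^2(\oM_{1,1})$. The space $H^2(\oM_{1,2})$ has the basis $\lambda,\psi_1$. The pullback to $\oM_{0,4}$ kills $\lambda$ but not $\psi_1$, and the pullback to $\oM_{1,1}\times\oM_{0,3}$ kills $\psi_1$ but not $\lambda$. Hence $\gamma\lambda=t'\lambda$ and $\gamma\psi_1=t\psi_1$. The classes $\psi_1^2$ and $\lambda\psi_1$ are equal and non-zero, since both have integral $1/24$. So $t'=t$.

In all the remaining cases of positive dimension, the pullbacks to the boundary are jointly injective on $H^2$, by (F3) for $\oM_{0,5}$ and by (F2) otherwise. As $H^1$ vanishes, we conclude by the K\"unneth formula and induction on the dimension.
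\end{proof}

\begin{definition}[Special automorphisms]
We denote by $\SG_h$ the kernel of $t$.
\end{definition}

Since $t(w(s))=s^2$, the group $\G_h(\Co)$ is generated by $w(\Co^\times)$ and $\SG_h(\Co)$. The Weil operator belongs to $\SG_h(\R)$.

\begin{lemma}\label{lem:SG}
The group $\SG_h$ preserves the Poincar\'e pairings and commutes with the pushforwards along the gluing maps. It acts trivially in genus zero and on the even cohomology in genus one.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:t}, it fixes an ample class $L$ on each $\oM_{g,n}$. It therefore fixes the top power of $L$, and preserves the pairing. Pushforwards are adjoint to pullbacks, so they are equivariant. The strata classes are, up to scalars, iterated pushforwards of $1$, and (F3) gives the last assertion.
\end{proof}

The next proof is the usual polarisation argument, familiar from Mumford--Tate groups.

\begin{proposition}\label{prop:reductive}
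The groups $\SG_h$ and $\G_h$ are proreductive.
\end{proposition}

\begin{proof}
Let $W$ be a finite direct sum of spaces $H^q(\oM_{g,n})$. The group $\SG_h$ fixes ample classes and preserves the Poincar\'e pairings. So the Lefschetz decomposition gives an $\SG_h$-invariant polarisation of $W$. A rational subrepresentation $W'\subset W$ is stable under $C$ after tensoring with $\R$. The polarisation is thus non-degenerate on $W'$, and the orthogonal of $W'$ is an invariant complement. Hence the image of $\SG_h$ in $\GL(W)$ has a faithful semisimple representation, so it is reductive. The group $\SG_h$ is the inverse limit of these images, and $\G_h$ is an extension of $\Gm$ by $\SG_h$.
\end{proof}

\section{Genus one}

In this section, we separate the odd cohomology of $\oM_{1,m}$ into cusp forms and multiplicity spaces, in a way compatible with all the operations. This description is well known; see for instance \cite{CF,Pet1,CLP}. We use it to compute $\G_1$, and then compare the answer with the Galois image.

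\subsection{The odd cohomology}
Let $\E\to\A_1=\M_{1,1}$ be the universal elliptic curve. Let $\V$ be the local system of its first cohomology groups, and put $\V_i=\Sym^i\V$. We write $H^1_!$ for the image of $H^1_c$ in $H^1$.

\begin{definition}[Parabolic cohomology and Hecke algebra]
For even $k\geqslant4$, we put $\Sk_k=H^1_!(\A_1,\V_{k-2})$. The \emph{Hecke algebra} $\T_k\subset\End(\Sk_k)$ is the $\Q$-algebra generated by the Hecke operators.
\end{definition}

By Eichler--Shimura theory \cite{DelF,Zuc}, the space $\Sk_k$ is the lowest weight part of $H^1(\A_1,\V_{k-2})$. It has Hodge types $(k-1,0)$ and $(0,k-1)$, and it carries a symplectic form for which the Hecke operators are self-adjoint. Over $\Co$, it is the orthogonal sum of the eigenplanes $M_f$, and $\T_k\otimes\Co$ is spanned by the projectors onto them.

\medskip

Consider the map $j\colon\Mc_{1,m}\to\A_1$ sending a curve to its Jacobian. It is smooth and projective. Once a marked point is chosen as the origin, its fibre over $E$ is an iterated blow-up of $E^{m-1}$ along the loci where points collide \cite{FM}. So $R^qj_*\Q$ is a sum of Tate twists of local systems $\V_i$, with $i\equiv q\bmod 2$ and $i\leqslant m-1$. We write
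\[
R^qj_*\Q=\bigoplus_i\V_i\otimes N^q_{i,m}\ ,\qquad\text{where}\quad N^q_{i,m}=\mathrm{Hom}\big(\V_i,R^qj_*\Q\big)\ .
\]
The stack $\A_1$ has cohomological dimension one, and the automorphism $-1$ kills the cohomology of $\V_i$ for odd $i$. Hence, for even $q$, we have
\[
H^q(\Mc_{1,m})=H^0(\A_1,R^qj_*\Q)\qquad\text{and}\qquad H^{q+1}(\Mc_{1,m})=H^1(\A_1,R^qj_*\Q)\ .
\]
Since $\oM_{0,m+2}$ has no odd cohomology, (F1) shows that the restriction from $\oM_{1,m}$ to $\Mc_{1,m}$ is injective in odd degrees. Its image is the lowest weight part, so
\begin{equation}\label{eq:odd}
H^{q+1}(\oM_{1,m})=H^1_!(\A_1,R^qj_*\Q)=\bigoplus_k\Sk_k\otimes N^q_{k-2,m}\ ,\qquad\text{for $q$ even.}
\end{equation}
The space $\Sk_k$ does not occur for $m<k-1$. For $m=k-1$ it occurs once, in degree $k-1$, and we identify it with this summand. By Consani and Faber \cite{CF}, it is exactly the alternating part of $H^\bullet(\oM_{1,k-1})$ under $\mathbb S_{k-1}$.

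\begin{lemma}\label{lem:structure}
The decomposition \eqref{eq:odd} has the following properties.
\begin{enumerate}
\item The summands for different $k$ are orthogonal. On each summand, the Poincar\'e pairing is the tensor product of the symplectic form of $\Sk_k$ with a pairing of multiplicity spaces.
\item The following maps have the form $\bigoplus_k\id_{\Sk_k}\otimes\varphi_k$ on odd cohomology: permutations of points, cup products with even classes, and pullbacks and pushforwards along the forgetful maps and along the gluing maps $\oM_{1,m'}\times\oM_{0,m''}\to\oM_{1,m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Dualising the injectivity above, every odd class lifts to $H^\bullet_c(\Mc_{1,m})$. So the Poincar\'e pairing is the cup product $H^1_c\otimes H^1\to H^2_c$ on $\A_1$, combined with the fibrewise intersection pairing. The first point follows from Schur's lemma.

The maps of stacks in the second point restrict to maps over $\A_1$ between the compact type loci. An even class restricts to a global section of some $R^qj_*\Q$. So the pullbacks and cup products in question are induced by morphisms of local systems, and they have the stated form. For pushforwards, take adjoints and use the first point.
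\end{proof}

\subsection{Automorphisms in genus at most one}

\begin{definition}[The groups $\mathbf S$ and $\mathbf M$]
Let $\mathbf S\subset\Gm\times\prod_k\GL(\Sk_k)$ be the group of families $(t,(\gamma_k)_k)$ such that $\gamma_k$ multiplies the symplectic form by $t^{k-1}$. Let $\mathbf M\subset\mathbf S$ be the subgroup where each $\gamma_k$ commutes with $\T_k$.
\end{definition}

The complex points of $\mathbf M$ are those displayed in the introduction. In particular, $\mathbf M$ is connected.

\begin{theorem}\label{thm:G1}
The assignment $\gamma\mapsto\big(t(\gamma),(\gamma|_{\Sk_k})_k\big)$ is an isomorphism $\G_1\cong\mathbf S$. An element of $\SG_1$ acts on \eqref{eq:odd} by $\bigoplus_k\gamma_k\otimes\id$.
\end{theorem}

\begin{proof}
An automorphism preserves $\Sk_k$, which is an isotypic component, and multiplies the top class of $\oM_{1,k-1}$ by $t^{k-1}$. So the map is well defined.

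\medskip

\textsc{Surjectivity.} Using $w$, it is enough to lift a family $(1,(\gamma_k)_k)$. Let $\gamma$ be the identity on even classes, and $\bigoplus_k\gamma_k\otimes\id$ on \eqref{eq:odd}. By Lemma~\ref{lem:structure}, it commutes with permutations, with separating pullbacks and with products by even classes, and it preserves the Poincar\'e pairing. It also commutes with the pullback to $\oM_{0,m+2}$, which kills the odd classes. Finally, for odd classes $u,u'$ and an even class $e$, we have
\[
\int\gamma u\cdot\gamma u'\cdot e=\int\gamma u\cdot\gamma(u'e)=\int uu'e\ .
\]
So $\gamma u\cdot\gamma u'=uu'=\gamma(uu')$, and $\gamma$ belongs to $\SG_1$.

\medskip

\textsc{Injectivity.} Let $\gamma$ lie in the kernel. It fixes the even classes by Lemma~\ref{lem:SG}. We prove by induction on $m$ that it fixes $H^q=H^q(\oM_{1,m})$ for odd $q$. Let $K^q\subset H^q$ be the common kernel of the pullbacks to the boundary, and let $B^q\subset H^q$ be the span of the pushforwards from the boundary. Then $B^q$ is the orthogonal of $K^{2m-q}$. By induction, $\gamma-\id$ kills $B^q$ and takes values in $K^q$. By (F2), we have $K^q=0$ for $q<m$, and thus $B^q=H^q$ for $q>m$. Only the case $q=m$ remains.

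By (F1), the quotient $H^m/B^m$ is $W_mH^m(\M_{1,m})$. As $\M_{1,m}$ is open in $\E^{m-1}$, this is a quotient of
\[
W_mH^m(\E^{m-1})=H^1_!\big(\A_1,H^{m-1}(E^{m-1})\big)\ ,
\]
in which the pushforwards from the divisors $z_i=0$ and $z_i=z_j$ vanish. Modulo the first family of divisors, the local system $H^{m-1}(E^{m-1})$ becomes $\V^{\otimes(m-1)}$. Modulo the second family as well, it becomes $\V_{m-1}$. These local systems are semisimple, so
\[
\dim K^m=\dim H^m/B^m\leqslant\dim\Sk_{m+1}\ .
\]
On the other hand, $\Sk_{m+1}\subset K^m$ by Lemma~\ref{lem:structure}, because this summand does not occur with fewer than $m$ points. Thus $K^m=\Sk_{m+1}$. The pairing is non-degenerate on it, so $H^m=\Sk_{m+1}\oplus B^m$, and $\gamma$ fixes both summands.
\end{proof}

\subsection{The Galois image}
The following statement is a weak form of Ribet's big image theorems \cite{Rib}. We include its short proof.

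\begin{proposition}\label{prop:Galois}
For every prime $\ell$, the Zariski closure of the image of $\Gal$ in $\G_1(\Q_\ell)$ is $\mathbf M_{\Q_\ell}$.
\end{proposition}

\begin{proof}
The Hecke correspondences are defined over $\Q$, so the image lies in $\mathbf M$. The character $t$ restricts to the inverse of the cyclotomic character. Over $\overline\Q_\ell$, the representation $M_f$ is unramified outside $\ell$, pure of weight $k(f)-1$, and crystalline at $\ell$ with Hodge--Tate weights $0$ and $k(f)-1$. Its Frobenius traces are the Hecke eigenvalues of $f$ \cite{DelF,Sch,Fal}.

Fix finitely many eigenforms, and let $\Gamma$ be the Zariski closure of the Galois image in $\Gm\times\prod_f\GL(M_f)$. Every algebraic representation of $\Gamma$ is crystalline at $\ell$ and unramified elsewhere. If it has finite image, it is unramified everywhere, hence trivial. So $\Gamma$ is connected. Likewise, a character of $\Gamma$ becomes unramified everywhere after an integral Tate twist. It is therefore a power of the cyclotomic character, and has even weight.

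Since $M_f$ has odd weight, it is irreducible. Thus $\Gamma$ is reductive, and its derived group $\Gamma'$ surjects onto each $\SL(M_f)$. Suppose that $\Gamma'$ does not surject onto $\SL(M_f)\times\SL(M_{f'})$. By Goursat's lemma, $\mathrm{Hom}_{\Gamma'}(M_f,M_{f'})$ is then a line, so $M_{f'}$ is a Tate twist of $M_f$. The Hodge--Tate weights show that the twist is trivial, and so $f=f'$. A subalgebra of a finite product of simple Lie algebras that surjects onto every pair of factors is the whole product. Hence $\Gamma'=\prod_f\SL(M_f)$. As $t$ has infinite order on $\Gamma$, the result follows.
\end{proof}

The groups $\mathbf S$ and $\mathbf M$ differ in every weight with at least two eigenforms, the first being $k=24$.

\section{Hecke operators}

In this section, we show that an automorphism in genus one extends to genus two only if it commutes with the Hecke operators. We first prove a vanishing criterion for boundary restrictions, and then apply it to classes supported over Humbert surfaces.

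\subsection{A Hodge index lemma}
Fix an even weight $k\geqslant4$, and put $a=k-2$ and $n=2a$. For a subset $I\subset\{1,\dots,n\}$ with complement $I^c$, consider the gluing map
\[
\xi_I\colon\oM_{1,I\sqcup\{*\}}\times\oM_{1,I^c\sqcup\{*\}}\to\oM_{2,n}\ ,
\]
and put $\delta=\frac12\sum_I\xi_{I*}(1)$. This class is the pullback of $\delta_1$ from $\oM_2$. Mumford's relation $10\lambda=\delta_0+2\delta_1$ \cite{Mum} gives
\begin{equation}\label{eq:Mumford}
\delta=5\lambda\qquad\text{on }\Mc_{2,n}\ .
\end{equation}

Taking $*$ as the origin defines a birational morphism $\Mc_{1,I\sqcup\{*\}}\to\E^I$ over $\A_1$. Pullback along it embeds $\V^{\otimes I}$ into $R^{|I|}j_*\Q$, compatibly with the intersection forms.

\begin{definition}[The subspaces $P_I$]
We put
\[
P_I=H^1_!\big(\A_1,\V^{\otimes I}\big)\subset H^{|I|+1}\big(\oM_{1,I\sqcup\{*\}}\big)\ .
\]
\end{definition}

This is a Hodge substructure, which vanishes when $|I|$ is odd. It is stable under $\SG_1$ by Theorem~\ref{thm:G1}, since it comes from a sub-local system.

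\begin{lemma}\label{lem:index}
Let $y\in H^{n+2}(\oM_{2,n})\otimes\Co$. Suppose that $\delta y=0$, and that $\xi_I^*y\in(P_I\otimes P_{I^c})\otimes\Co$ for every $I$. Then $\xi_I^*y=0$ for every $I$.
\end{lemma}

\begin{proof}
Let $|I|$ be even. The subspace $H^1(E)^{\otimes I}$ of the middle cohomology of $E^I$ is primitive for the product polarisation. So $(-1)^{|I|/2}$ times the intersection form polarises $\V^{\otimes I}$.

For a polarised variation of even weight on a curve, the Hodge structure on $H^1_!$ is computed by square integrable harmonic forms \cite{Zuc}. The pairing of a real class $u$ with $Cu$ is then the squared norm of its harmonic representative, multiplied by a universal sign $\varepsilon$. By the description of the Poincar\'e pairing in the proof of Lemma~\ref{lem:structure}, the symmetric form $\int u\cdot Cu'$ on $P_I\otimes\R$ is therefore definite of sign $\varepsilon(-1)^{|I|/2}$. Taking the Koszul sign into account, the corresponding form on $(P_I\otimes P_{I^c})\otimes\R$ is definite of sign
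\[
-\varepsilon^2(-1)^{|I|/2+|I^c|/2}=-(-1)^a=-1\ ,
\]
independently of $I$.

The hypotheses on $y$ define a rational subspace, so we may assume that $y$ is real. The projection formula gives
\[
0=2\int_{\oM_{2,n}}\delta y\cdot Cy=\sum_I\int\xi_I^*y\cdot C\,\xi_I^*y\ .
\]
All the terms are non-positive. So they all vanish, and so do the classes $\xi_I^*y$.
\end{proof}

\subsection{Humbert classes}
Let $s$ and $N$ be integers with $s^2-4N>0$. Consider the stack of pairs $(A,b)$, where $A$ is a principally polarised abelian surface and $b$ is a Rosati-symmetric endomorphism of $A$ whose characteristic polynomial on the tangent space is $X^2-sX+N$. It is finite and unramified over $\A_2$, and its image is a union of Humbert surfaces \cite[Chapter~IX]{vdG}. It is smooth of dimension two. Indeed, $b$ splits $H_1(A,\R)$ into two orthogonal symplectic planes, and one chooses a compatible complex structure on each of them.

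On a polarised product $E_1\times E_2$, such an endomorphism has the form
\begin{equation}\label{eq:b}
b=\begin{pmatrix}m_1&\phi^\vee\\ \phi&m_2\end{pmatrix},
\qquad m_1+m_2=s\ ,\qquad\deg\phi=m_1m_2-N\ ,
\end{equation}
with $m_1,m_2\in\mathbb Z$ and $\phi\colon E_1\to E_2$. The points with $\phi=0$ fill entire connected components, while those with $\phi\neq0$ form a curve. We discard the former components, and denote what remains by $\Hum_{s,N}$.

\medskip

Let $\X\to\A_2$ be the universal abelian surface and let $\X^n$ be its fibre power. Let $\iota\colon\X^n_{\Hum}\to\X^n$ be the finite map obtained by base change from $\Hum_{s,N}\to\A_2$. Let $\mathcal P$ be the rigidified Poincar\'e bundle on $\X^2$, and put $\beta=c_1\big((\id\times b)^*\mathcal P\big)$ on $\X^2_{\Hum}$. We define the algebraic class
\[
u_{s,N}=\iota_*\Big(\prod_{i=1}^a\mathrm{pr}_{i,a+i}^*\,\beta\Big)\in H^{n+2}(\X^n)\ .
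\]
Since $\mathcal P$ is biadditive, this class is \emph{multilinear}: pulling it back along multiplication by an integer $d$ in any one of the $n$ factors multiplies it by $d$.

The map sending a pointed smooth curve to the line bundles $\mathcal O(2p_i)\otimes\omega^{-1}$ extends to a morphism $\mathrm{aj}\colon\Mc_{2,n}\to\X^n$ over $\A_2$, by twisting to multidegree zero; see for instance \cite{Hai}.

\begin{definition}[Humbert class]
We denote by $x_{s,N}\in H^{n+2}(\oM_{2,n})$ any algebraic class whose restriction to $\Mc_{2,n}$ is $\mathrm{aj}^*u_{s,N}$.
\end{definition}

\begin{lemma}\label{lem:deltax}
For $s>0$, the class $\delta\,x_{s,0}$ is fixed by $\SG_2$.
\end{lemma}

\begin{proof}
Over $\Hum_{s,0}$, the universal surface is isogenous to the product of the two elliptic curves $\mathrm{im}(b)$ and $\mathrm{im}(s-b)$. So $\lambda$ restricts to a sum of two classes pulled back from $H^2(\A_1)=0$. Thus $\lambda\,u_{s,0}=0$, and \eqref{eq:Mumford} shows that $\delta\,x_{s,0}$ vanishes on $\Mc_{2,n}$. By (F1), it is the pushforward of an even class on $\oM_{1,n+2}$. We conclude by Lemma~\ref{lem:SG}.
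\end{proof}

As $x_{s,N}$ has even degree, its pullback $\xi_I^*x_{s,N}$ is the sum of a component in $H^{\mathrm{even}}\otimes H^{\mathrm{even}}$ and a component in $H^{\mathrm{odd}}\otimes H^{\mathrm{odd}}$.

\begin{lemma}\label{lem:oddpart}
For every $I$, the second of these components belongs to $P_I\otimes P_{I^c}$.
\end{lemma}

\begin{proof}
Let $e_I\colon\E^I\times\E^{I^c}\to\X^n$ be the map over $\A_1\times\A_1\to\A_2$ given by the inclusion $E_1\subset E_1\times E_2$ in the factors indexed by $I$, and by the inclusion $E_2\subset E_1\times E_2$ in the others. On the compact type locus, $\mathrm{aj}\circ\xi_I$ is the birational morphism to $\E^I\times\E^{I^c}$, followed by $e_I$ and by multiplication by $2$. So $\xi_I^*x_{s,N}$ restricts there to the pullback of $2^n\,e_I^*u_{s,N}$.

Multiplication by $d$ acts by $d^{\,i}$ on $H^i(E)$. Hence the multilinear class $e_I^*u_{s,N}$ lies in
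\[
H^2\big(\A_1\times\A_1,\V^{\otimes I}\boxtimes\V^{\otimes I^c}\big)=H^1\big(\A_1,\V^{\otimes I}\big)\otimes H^1\big(\A_1,\V^{\otimes I^c}\big)\ .
\]
Being algebraic, it lies in the lowest weight part, which is $P_I\otimes P_{I^c}$. Since restriction to compact type is injective on the odd cohomology in genus one, the lemma follows.
\end{proof}

We identify $\Sk_k\otimes\Sk_k$ with $\End(\Sk_k)$ using the symplectic form. Let
\[
r\colon H^{n+2}(\oM_{2,n})\to\Sk_k\otimes\Sk_k\cong\End(\Sk_k)
\]
be the pullback along $\xi_{\{1,\dots,a\}}$, followed by antisymmetrisation on each of the two factors $\oM_{1,k-1}$. This map is $\SG_2$-equivariant, with the conjugation action on $\End(\Sk_k)$.

Let $T^\circ_D\in\T_k$ be the operator defined by the cyclic isogenies of degree $D$. The usual Hecke operators are $T_D=\sum_{c^2\mid D}c^{\,a}\,T^\circ_{D/c^2}$. So the $T_D^\circ$ span $\T_k$, we have $T^\circ_p=T_p$ for $p$ prime, and $T^\circ_D$ is a polynomial in the $T_p$ with $p\mid D$. The following computation is a variant of those in \cite{GP,Lia}.

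\begin{lemma}\label{lem:Hecke}
There are positive rational numbers $\mu(m_1,m_2,c)$ such that
\[
r(x_{s,N})=\pm\sum_{\substack{m_1+m_2=s\\ m_1m_2>N}}\ \ \sum_{\substack{c\geqslant1\\ c^2\mid m_1m_2-N}}\mu(m_1,m_2,c)\ T^\circ_{(m_1m_2-N)/c^2}\ .
\]
\end{lemma}

\begin{proof}
Let $I=\{1,\dots,a\}$. By the previous proof, we have to compute $e_I^*u_{s,N}$. The fibre product of $\Hum_{s,N}$ and $\A_1\times\A_1$ over $\A_2$ parametrises the endomorphisms \eqref{eq:b} with $\phi\neq0$. Write $\phi=c\,\phi_0$, with $c\geqslant1$ and $\phi_0$ cyclic of degree $D=(m_1m_2-N)/c^2$. The components of this fibre product are then modular curves $Y_0(D)$, one for each triple $(m_1,m_2,c)$. They have the expected dimension, so they appear with positive intersection multiplicities.

By base change, $e_I^*u_{s,N}$ is the sum, with these multiplicities, of the pushforwards to $\E^a\times\E^a$ of the class $\prod_i\mathrm{pr}_{i,a+i}^*\beta$ from the families $E_1^a\times E_2^a$ over the curves $Y_0(D)$. On $E_1\times E_2\subset A\times A$, the bundle $(\id\times b)^*\mathcal P$ is the pullback of the Poincar\'e bundle of $E_2$ along $\phi\times\id$. So $\beta$ restricts to $\pm c$ times the bilinear component of the class of the graph of $\phi_0$.

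As $a$ is even, the product of the $a$ classes is $c^{\,a}$ times the multilinear component of the graph of $\phi_0^{\times a}\colon E_1^a\to E_2^a$. The pushforward of this graph to $\E^a\times\E^a$ is the correspondence defining $T_D^\circ$. Its component in $\Sk_k\otimes\Sk_k$ is therefore $T_D^\circ$, up to a sign depending only on $k$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
For every $2\leqslant h\leqslant\infty$, the image of $\G_h\to\G_1$ is $\mathbf M$. For every prime $\ell$, the image of $\Gal$ is Zariski dense in it.
\end{theorem}

\begin{proof}
The Galois action is defined in all genera, so the image of $\G_h$ contains $\mathbf M$ by Proposition~\ref{prop:Galois}. The weight cocharacter maps into $\mathbf M$. It remains to show that every $\gamma\in\SG_2(\Co)$ commutes with $\T_k$.

Let $p$ be a prime, and put $x=x_{p+1,0}$ and $y=\gamma x-x$. Since $\gamma$ is multiplicative and fixes $\delta$, Lemma~\ref{lem:deltax} gives $\delta y=0$. For every $I$, the automorphism $\gamma$ fixes the even component of $\xi_I^*x$ by Lemma~\ref{lem:SG}. The other component lies in the invariant subspace $P_I\otimes P_{I^c}$ by Lemma~\ref{lem:oddpart}. So $y$ satisfies the hypotheses of Lemma~\ref{lem:index}, and $r(y)=0$. In other words, $\gamma_k$ commutes with $r(x)$.

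We now apply Lemma~\ref{lem:Hecke} with $s=p+1$ and $N=0$. The pairs $(m_1,m_2)=(1,p)$ and $(p,1)$ contribute a non-zero multiple of $T_p$. For all other pairs, we have $2\leqslant m_1,m_2\leqslant p-1$, so every prime factor of $m_1m_2$ is smaller than $p$. Thus
\[
r(x)=\mu\,T_p+\big(\text{a polynomial in the $T_{p'}$, for primes $p'<p$}\big)\ ,\qquad\mu\neq0\ .
\]
By induction on $p$, the operator $\gamma_k$ commutes with every $T_p$.
\end{proof}

\begin{remark}
The proof does not assume any compatibility with the forgetful maps. Since the Galois action commutes with them, the theorem remains true if they are added to the tower.
\end{remark}

\begin{remark}
Grothendieck's two-level principle describes the tower of fundamental groupoids by generators in dimension one and relations in dimension two, all in genus at most one. Both parts fail for automorphisms of the cohomology. The group $\mathbf M$ is not of finite type, so an element of $\G_\infty$ is not determined by its action on any finite set of moduli spaces. And since $\mathbf M\neq\mathbf S$, an automorphism in genus at most one need not extend to genus two.
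\end{remark}

To extend the theorem to the even cohomology in genus two, we use the following standard lemma; compare \cite{PT}.

\begin{lemma}\label{lem:genus2}
Let $q$ be even, and let $m\geqslant0$.
\begin{enumerate}
\item The map $H^q_c(\M_{2,m})\to H^q(\M_{2,m})$ is zero.
\item The Hodge structure $W_qH^q(\M_{2,m})$ has type $(q/2,q/2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The stack $\M_{2,m}$ is open in the fibre power $\pi\colon\mathcal C^m\to\M_2$ of the universal curve, so it suffices to prove both statements for $\mathcal C^m$. The complex $R\pi_*\Q$ is the sum of its shifted cohomology sheaves. We are thus reduced to the groups $H^i(\M_2,R^{q-i}\pi_*\Q)$, with or without compact supports. The hyperelliptic involution kills them for odd $i$. As $\M_2$ has an affine coarse space of dimension three, the groups $H^i$ vanish for $i>3$ and the groups $H^i_c$ vanish for $i<3$. This proves the first point.

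For the second point, only $i=0$ and $i=2$ remain. The coefficients are sums of Tate twists of the irreducible symplectic local systems, which extend along the open immersion $\M_2\subset\A_2$. By (F1), applied to fibre powers of $\X$, the lowest weight classes come from $\A_2$. The groups $H^0(\A_2,-)$ are of Tate type. So are the groups $H^2(\A_2,-)$: they are dual to the groups $H^4_c(\A_2,-)$, which are sums of Tate structures by Petersen \cite[Theorem~2.1 and Remark~2.2]{Pet2}, and by \cite{Mum} for constant coefficients.
\end{proof}

\begin{corollary}\label{cor:Tate}
Let $2\leqslant h\leqslant\infty$, and let $W$ be a finite tensor product of cohomology groups in genus at most one and of even cohomology groups in genus two. Then $\G_h$ acts on $W$ through $\mathbf M$. A subspace of $W\otimes\Q_\ell$ is stable under $\Gal$ if and only if it is stable under $\G_h$. The classes of algebraic cycles in $W$ are fixed by $\SG_h$.
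\end{corollary}

\begin{proof}
The kernel $U$ of $\G_h\to\G_1$ is proreductive, being normal in $\G_h$. We show by induction on $m$ that it acts trivially on $H^q(\oM_{2,m})$ for even $q$. Let $H'$ be the sum of the non-trivial irreducible subrepresentations. By induction, $U$ acts trivially on the even cohomology of the source of every gluing map to $\oM_{2,m}$. So $H'$ pulls back to zero on the boundary, and it meets the span of the pushforwards trivially. By (F1), it comes from $H_c^q(\M_{2,m})$ and injects into $H^q(\M_{2,m})$. Lemma~\ref{lem:genus2} gives $H'=0$.

The assertion about subspaces now follows from Theorem~\ref{thm:main}. On an algebraic class of codimension $c$, an open subgroup of $\Gal$ acts by $t^c$. This subgroup is still Zariski dense, because $\mathbf M$ is connected. So $\G_h$ also acts by $t^c$.
\end{proof}

\section{Cohomological field theories}

In this section, we drop the compatibility with cup products, which plays no role in the definition of a CohFT. We determine how the cusp form classes compose in genus two. We then draw consequences for the deformation complex of \cite{DSVV} and for CohFTs.

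\subsection{The image of the gluing map}
For even $k,l\geqslant4$, let
\[
r_{k,l}\colon H^{k+l-2}(\oM_{2,k+l-4})\to\Sk_k\otimes\Sk_l
\]
be the pullback to $\oM_{1,k-1}\times\oM_{1,l-1}$, followed by antisymmetrisation on each factor. This map is $\Aut_2$-equivariant, and $r_{k,k}=r$.

\begin{theorem}\label{thm:gluing}
The map $r_{k,l}$ vanishes for $k\neq l$. The image of $r_{k,k}$ is the Hecke algebra $\T_k$, that is, $\bigoplus_f\Lambda^2M_f$ after extension of scalars to $\Co$.
\end{theorem}

\begin{proof}
For $D\geqslant1$, Lemma~\ref{lem:Hecke} shows that $r(x_{0,-D})$ is a non-zero multiple of $T^\circ_D$ plus a combination of the $T^\circ_{D'}$ with $D'<D$. So the image of $r_{k,k}$ contains $\T_k$.

Conversely, the complexified image of $r_{k,l}$ is stable under $\prod_f\SL(M_f)$ by Theorem~\ref{thm:main}. The invariants of this group in $(\Sk_k\otimes\Sk_l)\otimes\Co$ are zero for $k\neq l$, and are $\bigoplus_f\Lambda^2M_f=\T_k\otimes\Co$ for $k=l$. Every other irreducible subrepresentation is isomorphic to $\Sym^2M_f$, or to $M_f\otimes M_{f'}$ with $f\neq f'$. For the Borel subgroup stabilising the holomorphic lines, its highest weight vector has Hodge type $(q,0)$, where $q=k+l-2$.

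If such a subrepresentation were in the image, then $H^{q,0}(\oM_{2,k+l-4})$ would be non-zero, as $r_{k,l}$ is a morphism of Hodge structures. Pushforwards from divisors have no component of type $(q,0)$. So, by (F1), this space injects into $W_qH^q(\M_{2,k+l-4})\otimes\Co$. Since $q$ is even and positive, this contradicts Lemma~\ref{lem:genus2}.
\end{proof}

\begin{corollary}\label{cor:bare}
For $2\leqslant h\leqslant\infty$, every element of $\Aut_h(\Co)$ permutes the planes $M_f$ of each weight. Over $\Co$, the identity component of the image of $\Aut_h$ in $\prod_k\GL(\Sk_k)$ lies between $\prod_f\SL(M_f)$ and $\prod_f\GL(M_f)$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:gluing}, the operator $\gamma_k\otimes\gamma_k$ preserves $\bigoplus_f\Lambda^2M_f$. The tensors of rank two in this space are exactly the non-zero elements of the lines $\Lambda^2M_f$. So these lines are permuted, and with them the planes $M_f$. The lower bound follows from Theorem~\ref{thm:main}.
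\end{proof}

\subsection{The deformation complex of the identity}
We now work over $\Co$, and write $\mathcal O=H_\bullet(\oM)\otimes\Co$. Let $\epsilon\colon\Omega\mathrm B\mathcal O\to\mathcal O$ be the bar-cobar resolution. The deformation complex of the identity, introduced in \cite[Section~3.4]{DSVV}, is the convolution algebra $\widehat{\mathrm{Hom}}(\mathrm B\mathcal O,\mathcal O)$ twisted by $\epsilon$. Equivalently, it is the complex $\mathrm{Def}(\id)$ of derivations $\Omega\mathrm B\mathcal O\to\mathcal O$ along $\epsilon$. We keep its $\mathbb Z$-grading.

\begin{proposition}
The space $H_0(\mathrm{Def}(\id))$ acts on each $\Sk_k\otimes\Co$, preserving every plane $M_f$. Taking traceless parts gives a surjection
\[
H_0\big(\mathrm{Def}(\id)\big)\twoheadrightarrow\prod_f\mathfrak{sl}(M_f)\ .
\]
\end{proposition}

\begin{proof}
A cycle of degree zero is a derivation that is also a chain map. It induces a derivation of $H_\bullet(\Omega\mathrm B\mathcal O)\cong\mathcal O$, and boundaries induce zero. The resulting map to the degree zero derivations of $\mathcal O$ is surjective, with section $\theta\mapsto\theta\circ\epsilon$. These derivations form the Lie algebra of $\Aut_\infty$ over $\Co$, so Corollary~\ref{cor:bare} applies.
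\end{proof}

In the same way, passing to homology exhibits $\Aut_\infty(\Co)$ as a retract of the group of homotopy classes of homotopy automorphisms of $\mathcal O$.

\subsection{The action on CohFTs}
A CohFT on a finite dimensional graded space $A$ with a symmetric pairing is a family of even classes
\[
\alpha_{g,n}\in\big(H^\bullet(\oM_{g,n})\otimes A^{\otimes n}\big)^{\mathbb S_n}
\]
whose pullbacks along the gluing maps are given by contraction with the pairing. The group $\Aut_\infty(\Co)$ acts on CohFTs through the first tensor factor. Its subgroup $\G_\infty(\Co)$ respects the tensor product of CohFTs.

For an eigenform $f$ of weight $k$, let $\alpha_f\in M_f\otimes A^{\otimes(k-1)}$ be the corresponding component of $\alpha_{1,k-1}$. We denote by $\circ$ the contraction of one pair of factors of $A$.

\begin{corollary}[Hecke orthogonality]
Every CohFT satisfies
\[
\alpha_f\circ\alpha_{f'}=0\quad\text{for }f\neq f'\ ,
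\qquad\text{and}\qquad
\alpha_f\circ\alpha_f\in\Lambda^2M_f\otimes A^{\otimes(2k-4)}\ .
\]
\end{corollary}

\begin{proof}
By the gluing axiom, $\alpha_f\circ\alpha_{f'}$ is the component in $M_f\otimes M_{f'}$ of $(r_{k,l}\otimes\id)(\alpha_{2,k+l-4})$, where $l$ is the weight of $f'$. We conclude by Theorem~\ref{thm:gluing}.
\end{proof}

\begin{proposition}
Let $\gamma\in\Aut_\infty(\Co)$ act on some $\Sk_k\otimes\Co$ by a non-scalar operator. Then there is a CohFT $\alpha$ of rank $2k$ such that $\gamma\cdot\alpha$ is not isomorphic to any Givental transform of $\alpha$.
\end{proposition}

\begin{proof}
Choose $\omega\in\Sk_k\otimes\Co$ with $\gamma\omega\notin\Co\omega$. This class restricts to zero on the boundary, and its degree equals the number $k-1$ of marked points. To such a class, Pandharipande and Zvonkine \cite[Theorem~5]{PZ} attach a CohFT $\alpha$ of rank $2k$; see also \cite[Section~2.3]{DSVV}. Its values of positive degree are multiples of pullbacks of $\omega$ along forgetful maps, and they include $\omega$ itself.

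By Lemma~\ref{lem:structure}, the odd classes occurring in $\alpha_{1,m}$ lie in the subspace $\omega\otimes N^\bullet_{k-2,m}$ of \eqref{eq:odd}. The Givental action is built from linear operations on $A$, products with even classes, and pushforwards along gluing and forgetful maps \cite[Section~4]{DSVV}. An odd term in genus one involves exactly one vertex of genus one, all the others having genus zero. So, by the same lemma, the odd genus one classes of any Givental transform of $\alpha$ lie in the same subspaces. This property is invariant under isomorphisms of CohFTs. It fails for $\gamma\cdot\alpha$, which takes the value $\gamma\omega$.
\end{proof}

Whether $\Gal$ is Zariski dense in the whole group $\G_\infty$ remains open. A concrete test is provided by the motive of the cusp form of weight $18$, which occurs both in $H^{17}(\oM_{1,17})$ and in $H^{17}(\oM_{2,14})$, see \cite{CKPPPS}. Density would require the two copies to be isomorphic as representations of $\G_\infty$, and the arguments above do not decide this.

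\end{document}
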